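\documentclass[twoside,reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb,a4}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Gel'fand's problem under Ricci bounds]{Quantitative stability of Gel'fand's inverse problem under Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We study closed Riemannian manifolds with bounded Ricci curvature, bounded diameter and volume bounded from below. Honda and Lu showed, by compactness, that such a manifold depends continuously on its heat kernel on a small ball. We prove a quantitative estimate. If two heat kernels differ by at most $\delta$ on a ball for times in $[1,2]$, then the Gromov--Hausdorff distance between the manifolds is at most $C\exp(-c\sqrt{\log\log(1/\delta)})$. For Einstein manifolds, and more generally when $\nabla\Ric$ is bounded, the estimate improves to $C(\log(1/\delta))^{-c}$. No bound on the sectional curvature or the injectivity radius is assumed, so the manifolds may develop singularities and change topology. The same estimates are obtained for finite spectral data.
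\end{abstract}

\section{Introduction and main results}

The subject of this paper is the stability of the inverse spectral problem on a closed manifold whose curvature is allowed to concentrate. The problem originates with Gel'fand \cite{Gel}, who asked whether an elliptic operator can be found from its eigenvalues and the boundary values of its eigenfunctions. For Riemannian manifolds with boundary it was solved by Belishev and Kurylev \cite{BK} with the boundary control method, which relies on Tataru's unique continuation theorem \cite{Tat}. Krupchyk, Kurylev and Lassas \cite{KKL} carried the method over to closed manifolds, with eigenfunctions observed in the interior.

Since the problem is ill-posed, stability can hold only within a class of manifolds with a priori bounds. Abstract stability, without a rate, was proved in \cite{AKKLT} for manifolds with boundary and in \cite{KLLY} for closed manifolds with bounded sectional curvature. The first rate is due to Bosi, Kurylev and Lassas \cite{BKL}. They bounded the Gromov--Hausdorff distance by $C(\log\log(1/\delta))^{-c}$, where $\delta$ is the error in the data, assuming bounds on the diameter, the injectivity radius, and the Ricci tensor with three derivatives. A rate of the same type for manifolds with boundary was found in \cite{BILL}. A triple logarithmic rate for the regular part of a fixed orbifold was found in \cite{LLY}. All these rates require a uniform bound on the full curvature tensor.

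Such a bound fails in the most natural families of Einstein metrics, for instance when Ricci-flat metrics on a K3 surface degenerate to an orbifold. The class suited to these families is $\mathfrak M=\mathfrak M(n,v,D)$, $n\ge2$. It consists of the closed connected smooth $n$-manifolds with
\[
|\Ric|\le n-1,\qquad \Vol(M)\ge v,\qquad \operatorname{diam}(M)\le D .
\]
Recently Honda and Lu \cite{HL} proved uniqueness for a class of singular spaces containing the limits of $\mathfrak M$, and deduced that the inverse problem is stable in $\mathfrak M$. Their argument is by contradiction and gives no modulus of continuity. To our knowledge none has been found, even for Einstein manifolds. Our aim is to provide one.

Let $H(t,x,y)$ be the heat kernel, and fix $R\in(0,1]$. We say that $(M_1,p_1)$ and $(M_2,p_2)$ have \emph{$\delta$-close heat data} if there is a set $\cC\subset M_1\times M_2$ such that
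\begin{equation}\label{net}
\begin{gathered}
(p_1,p_2)\in\cC,\ \text{ and every point of } B(p_i,R) \text{ is within distance }\delta\\
\text{of the $i$-th projection of }\cC,\quad i=1,2,
\end{gathered}
\end{equation}
and
\begin{equation}\label{data}
|H_1(t,z_1,z_1')-H_2(t,z_2,z_2')|\le\delta,\qquad 1\le t\le2,\quad (z_1,z_2),(z_1',z_2')\in\cC .
\end{equation}
The set $\cC$ may be finite, and the metrics on the two balls are not assumed to be known.

A \emph{correspondence} is a set $\cR\subset M_1\times M_2$ that projects onto both factors. Its \emph{distortion} is the supremum of $|d_1(x,x')-d_2(y,y')|$ over $(x,y),(x',y')\in\cR$.

\begin{thm}\label{thm1}
There are $C,c>0$, depending only on $n,v,D,R$, with the following property. If $M_1,M_2\in\mathfrak M$ have $\delta$-close heat data, $0<\delta<1/20$, then
\[
d_{GH}(M_1,M_2)\le\omega(\delta),\qquad \omega(\delta)=C\exp\big(-c\sqrt{\log\log(1/\delta)}\,\big).
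\]
More precisely, $\cC$ is contained in a correspondence $\cR$ of distortion at most $\omega(\delta)$. There is also a Borel map $\pi:M_2\to M_1$ with $(\pi(y),y)\in\cR$ such that, for all Lipschitz functions $f$,
\[
\Big|\int_{M_2}f\circ\pi\,dV_2-\int_{M_1}f\,dV_1\Big|\le\omega(\delta)\,(\|f\|_\infty+\Lip f).
\]
\end{thm}

This modulus tends to zero faster than any negative power of $\log\log(1/\delta)$. It therefore improves on \cite{BKL} even in the class considered there. One derivative of the Ricci tensor gives more.

\begin{thm}\label{thm2}
Assume in addition that $|\nabla\Ric|\le\Lambda$ on $M_1$ and $M_2$, as is the case for Einstein manifolds. Then Theorem \ref{thm1} holds with
\[
\omega(\delta)=C\big(\log(1/\delta)\big)^{-c},
\]
where $C$ and $c$ may also depend on $\Lambda$.
\end{thm}

As pointed out in \cite{BKL}, Mandache's examples \cite{Man} indicate that no rate better than logarithmic should be expected.

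For spectral data, let $\lambda^i_j$ and $\phi^i_j$, $j\ge0$, be the eigenvalues and some real orthonormal eigenfunctions of $-\Delta$ on $M_i$.

\begin{cor}\label{cor}
Let $M_1,M_2\in\mathfrak M$ and let $\cC$ satisfy \eqref{net}. Suppose that
\[
|\lambda^1_j-\lambda^2_j|\le\delta,\qquad|\phi^1_j(z_1)-\phi^2_j(z_2)|\le\delta
\]
for $0\le j\le J$ and $(z_1,z_2)\in\cC$. Then the heat data are $C(\delta+e^{-cJ^{2/n}})$-close, so the above theorems apply. In particular, in the setting of Theorem \ref{thm2},
\[
d_{GH}(M_1,M_2)\le C\big((\log(1/\delta))^{-c}+J^{-c}\big).
\]
\end{cor}

We follow the plan of \cite{KKL}. There the data provide a model of $L^2(M)$ in which norms, waves and their traces on the observation set can be computed without knowing $M$. Functions supported in a subdomain are then recognized in the model by vanishing conditions on the observation set. The distances within that set come from Varadhan's formula. We compare two such models by a contraction $U:L^2(M_1)\to L^2(M_2)$, and use the vanishing conditions to show that $U$ is nearly induced by a map between the manifolds.

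The main difficulty is to make the vanishing conditions quantitative. Estimates for Tataru's theorem were obtained in \cite{BKL,BILL,LL,FO,LLY}. Their constants grow at least exponentially as the time approaches the optimal one, and they depend on a global bound for the curvature. We prove an estimate along a single minimizing geodesic $\gamma$. Under the hypothesis of Theorem \ref{thm2}, its cost is polynomial in the time margin and in $\exp\int_\gamma ds/\varrho$, where $\varrho$ is the local regularity scale. By the work of Cheeger and Naber \cite{CN}, this integral is only logarithmically large for most geodesics ending at any given point. The proof uses the Gaussian regularization in time of Robbiano \cite{Rob} and Tataru \cite{Tat}, and hyperboloids as in \cite{FO}. It replaces the iteration of Carleman estimates by a differential inequality in the regularization parameter, in the spirit of Davies' weighted heat estimates \cite{Dav}.

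Section \ref{s2} collects the geometric tools. Section \ref{s3} is devoted to unique continuation. The results stated above are proved in Section \ref{s4}, and Section \ref{s5} discusses limit spaces and what remains open.

\section{Auxiliary results}\label{s2}

Throughout, $M\in\mathfrak M$. The letters $C,c$ denote positive constants depending only on $n,v,D,R$, and on $\Lambda$ in the setting of Theorem \ref{thm2}. For small $\theta>0$ we put
\[
K=K(\theta)=\begin{cases}\sqrt{\log(1/\theta)}&\text{in the setting of Theorem \ref{thm1}},\\ 1&\text{in the setting of Theorem \ref{thm2}},\end{cases}
\]
which lets us treat both theorems at once.

\subsection{Heat kernel and waves}
Let $P_t=e^{t\Delta}$. By volume comparison, $ca^n\le\Vol B(x,a)\le Ca^n$ for $0<a\le D$. We use the following standard bounds for $0<t\le4$; see \cite{LY,DP} for the first line and \cite{BGL} for the other two.
\begin{gather}
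H(t,x,x)\le Ct^{-n/2},\qquad H(t,x,y)\le Ct^{-n}e^{-d(x,y)^2/4t},\label{gauss}\\
|\nabla P_tf|^2\le e^{Ct}P_t|\nabla f|^2,\label{BE1}\\
2te^{-Ct}|\nabla P_tf|^2\le P_t(f^2)-(P_tf)^2\le2te^{Ct}P_t|\nabla f|^2 .\label{BE2}
\end{gather}
They imply
\begin{equation}\label{ultra}
\|P_tf\|_\infty+\sqrt t\,\|\nabla P_tf\|_\infty\le Ct^{-n/4}\|f\|_2 .
\end{equation}
Laplacian comparison gives $\Delta d(x,\cdot)\le C/d(x,\cdot)$ in the sense of distributions. Hence
\begin{equation}\label{moment}
\int H(t,x,y)\,d(x,y)^2\,dV(y)\le Ct .
\end{equation}

\begin{lem}\label{varadhan}
For $0<t\le1/2$ we have $|4t\log H(t,x,y)+d(x,y)^2|\le C\sqrt t$.
\end{lem}

\begin{proof}
The upper bound follows from \eqref{gauss}. For $t'<t$ and $1<\alpha\le2$, the Harnack inequality of \cite{LY} gives
\[
H(t',x,x)\le H(t,x,y)\Big(\frac t{t'}\Big)^{n\alpha/2}\exp\Big(\frac{\alpha\, d(x,y)^2}{4(t-t')}+\frac{Ct}{\alpha-1}\Big).
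\]
Take $t'=t^2$ and $\alpha=1+\sqrt t$, and use $H(t',x,x)\ge1/\Vol(M)\ge c$.
\end{proof}

For a solution $u$ of $\p_t^2u=\Delta u$ on $\R\times M$, put
\[
u_\sigma(t,z)=(4\pi\sigma)^{-1/2}\int_\R e^{-(t-t')^2/4\sigma}u(t',z)\,dt' .
\]
This is again a solution. It satisfies $\p_\sigma u_\sigma=\p_t^2u_\sigma$ and $(u_\sigma)_{\sigma'}=u_{\sigma+\sigma'}$. If $u=\cos(t\sqrt{-\Delta})f$, then $u_\sigma=\cos(t\sqrt{-\Delta})P_\sigma f$. If $|u|\le1$, then
\begin{equation}\label{leak}
|u_\sigma(t,z)|\le\sup_{|t'-t|\le b}|u(t',z)|+e^{-b^2/4\sigma}.
\end{equation}
The same inequality holds for $L^2$ norms over a fixed subset of $M$.

\subsection{The regularity scale}
The harmonic radius $r_h(x)$ is the supremum of those $a$ for which there are harmonic coordinates, centred at $x$ and ranging over the Euclidean ball of radius $a$, with $|g_{ij}-\delta_{ij}|+a|\p g_{ij}|\le10^{-3}$. Let
\[
\varrho(x)=\sup\{a\le1:\ r_h\ge a\text{ on }B(x,a)\}.
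\]
This function is positive and $1$-Lipschitz.

We use the following theorem of Cheeger and Naber \cite{CN}, which holds with any exponent below $4$ in place of $2$. If $|\Ric|\le n-1$ and $\Vol B(x,1)\ge v'$, then the $a$-neighbourhood of $\{r_h\le a\}$ meets $B(x,1)$ in a set of volume at most $C(n,v')a^2$.

After rescaling, this gives $\Vol(\{\varrho<as\}\cap B(x,s))\le Ca^2s^n$ for $a,s\le1$. Therefore
\begin{equation}\label{CN}
\int_{B(x,s)}\varrho^{-1}\,dV\le Cs^{n-1},\qquad x\in M,\quad 0<s\le 2D .
\end{equation}

For a unit speed minimizing geodesic $\gamma:[0,d]\to M$ and $0<\e\le1/2$, define
\[
I_\e(\gamma)=\int_\e^{d-\e}\frac{da}{\varrho(\gamma(a))}\quad\text{if }d\ge3\e,\qquad I_\e(\gamma)=0\quad\text{otherwise}.
\]
The next lemma is a variant of the segment inequality \cite{CC}. It holds for every $y$, however large the curvature is near $y$.

\begin{lem}\label{segment}
Let $y\in M$, and let $\gamma_z$ be the minimizing geodesic from $z$ to $y$, which is unique for almost every $z$. Then $\int_MI_\e(\gamma_z)\,dV(z)\le C\log(1/\e)$.
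\end{lem}

\begin{proof}
Use polar coordinates at $y$. Along a minimizing ray, the volume density at radius $d$ is at most $C(d/a)^{n-1}$ times the density at radius $a\le d$. Integrating first in $d$, we bound the integral by
\[
C\int_{M\setminus B(y,\e)}d(w,y)^{1-n}\varrho(w)^{-1}\,dV(w).
\]
By \eqref{CN}, each dyadic annulus contributes at most $C$.
\end{proof}

\begin{lem}\label{eikonal}
There is a constant $c_0\in(0,1/8]$ such that the following holds for all small $\theta$. If $\rho\le c_0\varrho(y)/K$, then on the set $\{\rho/4<d(\cdot,y)<5\rho\}$ there is a smooth function $r$ with
\[
|r-d(\cdot,y)|\le\theta\rho,\qquad \big||\nabla r|^2-1\big|+\rho\big|\nabla|\nabla r|^2\big|\le\theta,\qquad\rho|\Hess r|\le C .
\]
\end{lem}

\begin{proof}
Rescale so that $\varrho(y)=1$. In harmonic coordinates,
\[
g^{ab}\p_a\p_bg_{ij}=-2\Ric_{ij}+Q_{ij}(g,\p g),
\]
and the right-hand side is bounded. Hence $g$ is bounded in the Zygmund space $C^2_*$ on the ball of radius $1/2$; see \cite{AKKLT}. After a cutoff, a Littlewood--Paley truncation at frequency $\theta^{-2}$ gives a smooth metric $g'$ on a smaller ball with
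\[
\|g-g'\|_{C^1}\le C\theta^2,\qquad\|g'\|_{C^2}\le C\log(1/\theta).
\]
If $|\nabla\Ric|\le\Lambda$, Schauder estimates bound $g$ in $C^2$, and we take $g'=g$.

In both cases the sectional curvature of $g'$ is at most $CK^2$ in absolute value. The Christoffel symbols of $g'$ are bounded, so there are no geodesic loops at $y$ shorter than some $c$. Thus the injectivity radius of $g'$ at $y$ is at least $c/K$.

Let $r$ be the $g'$-distance from $y$. For small $c_0$ it is smooth on our annulus, $|\nabla r|_{g'}=1$, and $\rho|\Hess_{g'}r|\le C$ by Hessian comparison. Replacing $g'$ by $g$ changes the scale-invariant quantities in the statement by $O(\theta^2)$.
\end{proof}

\subsection{Separation of points by distance functions}
We shall control distances only to most points of the observation ball. The next lemma shows that this is enough to locate a point.

\begin{lem}\label{separation}
There is a constant $\kappa\ge1$ such that, for $x\ne x'$ and $a>0$,
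\[
\Vol\{z:\ |d(z,x)-d(z,x')|\le a\}\le Ca\,d(x,x')^{-\kappa}.
\]
\end{lem}

\begin{proof}
Let $d=d(x,x')$. We may assume that $a\le d/4$. Put
\[
f=d(\cdot,x)-d(\cdot,x'),\qquad S=d(\cdot,x)+d(\cdot,x')\ge d .
\]
Almost everywhere, $\nabla f\cdot\nabla S=0$ and $|\nabla f|^2+|\nabla S|^2=4$.

Let $0\le\chi\le1$ be smooth, equal to $1$ on $[-a,a]$ and supported in $(-2a,2a)$. Where $|f|<2a$, both distances are at least $S/4$. Hence $\Delta S\le C_1/S$ there, for some $C_1\ge1$. Test this inequality against $\chi(f)S^{-C_1}$ and put $\kappa=C_1+1$. We get
\[
\int\chi(f)S^{-\kappa}|\nabla S|^2\le\int\chi(f)S^{-\kappa},
\]
and consequently
\[
3\int\chi(f)S^{-\kappa}\le d^{-\kappa}\int\chi(f)|\nabla f|^2 .
\]

The measure $\Delta d(\cdot,x)$ has total mass zero and is bounded above by the integrable function $C/d(\cdot,x)$. So $\Delta f$ has total variation at most $C$. The primitive of $\chi$ vanishing at $0$ is bounded by $2a$, and an integration by parts gives $\int\chi(f)|\nabla f|^2\le Ca$. Since $S\le2D$, the lemma follows.
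\end{proof}

\section{Unique continuation along a geodesic}\label{s3}

In this section $u$ is a smooth solution of $\p_t^2u=\Delta u$ on $\R\times M$ with
\begin{equation}\label{apriori}
|u|+|\p_tu|+|\nabla u|\le1 .
\end{equation}
Then $u_\sigma$ also satisfies \eqref{apriori}, and $|\Delta u_\sigma|=|\p_t^2u_\sigma|\le C\sigma^{-1/2}$.

\begin{thm}\label{UC}
There are constants $N\ge16$ and $\theta_0>0$ with the following property. Let $\theta\le\theta_0$ and $\e\le1/2$. Let $\gamma$ be a minimizing geodesic of length $d$ from $z$ to $y$ such that
\begin{equation}\label{cost}
NK(\theta)\big(I_\e(\gamma)+\log(1/\e)\big)\le\log(1/\theta).
\end{equation}
If $|u|\le e^{-1/\theta}$ on $[-T,T]\times B(z,3\e)$, then there is a point $y'$ with $d(y,y')\le\e$ such that
\[
|u_{\sqrt\theta}(t,y')|\le\exp(-\theta^{-1/4})\qquad\text{for }|t|\le T-d-\e .
\]
\end{thm}

\subsection{Passing from one ball to the next}
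We propagate a whole family of estimates, indexed by $\sigma$, in which the loss of time decreases as $\sigma$ grows. Let $\eta\in(0,1/4]$ and $k_0\ge1$ be constants to be fixed below, and put $A=\theta^{-k_0}$. For $\sigma_0\ge\theta$, we say that $\cP(y,\rho,T,\sigma_0)$ holds if
\[
|u_\sigma(t,z)|\le A\exp\Big(-\frac{\min\{b_+,\rho\}^2}{16\sigma}\Big),\qquad b=T-d(z,y)-|t|-\rho\Big(\frac{\sigma_0}\sigma\Big)^\eta,
\]
for all $\sigma\in[\sigma_0,\sqrt\theta]$, $t\in\R$ and $z\in B(y,\rho)$.

The point of the next lemma is that one step changes $\sigma_0$ only by a constant factor.

\begin{lem}\label{step}
One can choose $\eta$, $k_0$ and $C_0\ge1$ so that the following holds for all small $\theta$. Let $\theta^{1/16}\le\rho\le c_0\varrho(y)/K$ and $T\ge4\rho$, and assume $\cP(y,\rho,T,\sigma_0)$. Then
\[
\cP\big(y',\rho',T-d(y,y'),C_0\sigma_0\big)
\]
holds whenever $d(y,y')\le\rho$ and $\rho/2\le\rho'\le2\rho$.
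\end{lem}

\begin{proof}
Rescale distance and time so that $\rho=1$. This preserves \eqref{apriori} and divides $\sigma$ and $\sigma_0$ by $\rho^2$. In the new units $\theta\le\sigma\le\theta^{3/8}$, and $\varkappa:=(\sigma_0/\sigma)^\eta$ lies in $[\theta^{1/8},1]$. We write $d=d(\cdot,y)$ and take $r$ from Lemma \ref{eikonal}. The letter $k$ denotes exponents depending only on $n$.

\smallskip
\emph{Step 1. The weight.} Fix $t_0$ with $|t_0|\le T-4$, and put
\begin{gather*}
h=16\varkappa,\qquad\xi=4-r,\qquad\vartheta=\sqrt{(t-t_0)^2+h},\qquad\zeta=\xi-\vartheta,\\
q=1-\vartheta_t^2=\frac h{\vartheta^2},\qquad\ell=q\vartheta,\qquad
\Phi=\frac{\zeta_+^2}{512\sigma},\qquad\tau=\frac{\zeta_+}{256\sigma},\qquad\tau'=\frac{1_{\zeta>0}}{256\sigma}.
\end{gather*}
Let $\chi=\chi_1(t-t_0)\chi_2(r)$. Here $\chi_1$ equals $1$ on $[-4,4]$ and is supported in $[-5,5]$, while $\chi_2$ equals $1$ on $[3/4,4]$ and is supported in $[1/2,9/2]$. Set
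\[
\tilde u=\chi u_\sigma,\qquad w=e^\Phi\tilde u,\qquad\Box=\Delta-\p_t^2 .
\]
The function $w$ has compact support and belongs to $W^{2,\infty}$. Since $h\ge\sqrt\sigma$, on its support we have
\begin{equation}\label{sizes}
\vartheta\le7,\qquad q,\ell\ge c\sqrt\sigma,\qquad\theta\tau\le1,\qquad\theta\tau'\le1 .
\end{equation}
Integrals are taken over $\R\times M$ unless stated otherwise.

Where $\zeta>0$ we have $\vartheta<4$, and so $\vartheta\ge|t-t_0|+2\varkappa$. Hence there
\[
\zeta\le\min\{4,\ T-d-|t|-\varkappa\}.
\]
The hypothesis therefore gives $e^{2\Phi}|u_\sigma|\le A$ on $\{1/4<d<1\}$.

Let $\varphi(r)\ge0$ be a cutoff equal to $1$ on $[1/2,3/4]$ and supported in $(1/3,9/10)$. For fixed $t$,
\[
\int_M\varphi e^{2\Phi}|\nabla u_\sigma|^2=-\int_Mu_\sigma\dv(\varphi e^{2\Phi}\nabla u_\sigma)\le CA/\sigma .
\]
Outside $\{1/2\le r\le3/4\}$, the weight $\Phi$ vanishes on the support of $d\chi$. As $\Box\tilde u=[\Box,\chi]u_\sigma$, we conclude that
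\begin{equation}\label{source}
\int|e^\Phi\Box\tilde u|^2\le CA/\sigma .
\end{equation}

\smallskip
\emph{Step 2. A weighted inequality.} We claim that
\begin{equation}\label{hardy}
\frac1\sigma\int\tau\ell w^2\le C_1\int(w_t^2+\tau^2w^2)+C\sigma^{-k}A,
\end{equation}
with $C_1$ independent of $\eta$ and $k_0$.

Put $Z=\nabla\xi+\vartheta_t\p_t$ and $X=Zw/q$. Then
\begin{equation}\label{conj}
e^\Phi\Box\tilde u=\Box w-2\tau qX+\tau^2qw-Vw,\qquad V=\Box\Phi-\tau^2(|\nabla\xi|^2-1).
\end{equation}
Since $\Box\Phi=\tau'(q+O(\theta))+\tau(\Delta\xi+q/\vartheta)$, the bounds \eqref{sizes} give
\begin{equation}\label{V}
\vartheta|V|\le\tau'\ell+C(\tau+1).
\end{equation}

Let $\nabla^\perp w$ be the part of $\nabla w$ orthogonal to $\nabla\xi$, and put
\[
E=q^{-1}|\nabla^\perp w|^2+X^2+w_t^2+(\tau^2+\sigma^{-1})w^2 .
\]
We have $\nabla\xi\cdot\nabla w=qX-\vartheta_tw_t$, so $|\nabla w|^2\le CE$. Using Lemma \ref{eikonal}, the identity $2\Hess\xi(\nabla\xi,\cdot)=d|\nabla\xi|^2$, and $\theta/q\le C\sqrt\sigma$, we find
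\begin{gather}
q^{-1}(|\nabla w|^2-w_t^2)=q^{-1}|\nabla^\perp w|^2+qX^2-2\vartheta_tXw_t-w_t^2+O(\sqrt\sigma E),\label{lagr}\\
q^{-1}|\Hess\xi(\nabla w,\nabla w)|\le CE .\label{hess}
\end{gather}

First we multiply \eqref{conj} by $Yw=\vartheta X$, where
\[
Y=\frac\vartheta qZ=\frac\vartheta q\nabla\xi+\frac{t-t_0}q\,\p_t .
\]
The $t$-derivatives of the two coefficients of $Y$ are $3\vartheta_t/q$ and $3/q-2$. Moreover,
\[
\frac{3\vartheta_t}q\,w_t\,\nabla\xi\cdot\nabla w+\Big(\frac3q-2\Big)w_t^2=3\vartheta_tXw_t+w_t^2 .
\]
Integration by parts thus gives
\[
\int\Box w\,Yw=\int\Big(-\frac\vartheta q\Hess\xi(\nabla w,\nabla w)+3\vartheta_tXw_t+w_t^2+\frac{\dv Y}2\big(|\nabla w|^2-w_t^2\big)\Big).
\]
As $|\dv Y|\le C/q$, this is $O(\int E)$ by \eqref{lagr} and \eqref{hess}.

Next, the field $qY=\vartheta\nabla\xi+(t-t_0)\p_t$ has bounded divergence, and $qY\zeta=\ell+O(\theta)$. Hence
\[
\int\tau^2qw\,Yw=-\frac12\int\dv(\tau^2qY)\,w^2=-\int\tau\tau'\ell w^2+O\Big(\int E\Big).
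\]
Finally, $-2\tau qX\,Yw=-2\tau\ell X^2$. Together with \eqref{source} and \eqref{V}, these identities give
\begin{equation}\label{first}
2\int\tau\ell X^2+\int\tau\tau'\ell w^2\le C\int E+\int\tau'\ell|wX|+CA/\sigma .
\end{equation}

Now we multiply \eqref{conj} by $w/q$ and obtain
\[
\int\frac{|\nabla w|^2-w_t^2}q=\int\Big((1/q)_t\,ww_t-2\tau wX+\tau^2w^2-\frac Vqw^2-\frac wq\,e^\Phi\Box\tilde u\Big).
\]
Here $|(1/q)_t|\le2/\ell\le C\sigma^{-1/2}$, and $|V|/q\le C(\tau^2+\sigma^{-1})$ by \eqref{V}. For small $\sigma$ the error term in \eqref{lagr} can be absorbed, and so
\begin{equation}\label{second}
\int E\le C\int\big(X^2+w_t^2+(\tau^2+\sigma^{-1})w^2\big)+CA/\sigma^2 .
\end{equation}

Insert \eqref{second} into \eqref{first}, and let $G=\{\zeta\ge C_2\sqrt\sigma\}$ with $C_2$ large. On $G$ we have $\tau\ell\ge cC_2$ and $\tau'\le\sigma^{-1}\le\tau^2$. Therefore, on $G$,
\[
CX^2\le\tau\ell X^2,\qquad\tau'\ell|wX|\le\tfrac12\tau\tau'\ell w^2+\tau\ell X^2 .
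\]
Outside $G$ the weight $\Phi$ is bounded, so all the integrands are $O(\sigma^{-k})$ by \eqref{apriori}. This proves \eqref{hardy}.

\smallskip
\emph{Step 3. Differentiation in $\sigma$.} We have $\p_\sigma\tilde u=\tilde u_{tt}-[\p_t^2,\chi]u_\sigma$. The commutator term is bounded and supported where $\Phi=0$. Also
\[
\p_\sigma\Phi=\frac{\eta\tau\ell}{2\sigma}-128\tau^2,\qquad\Phi_t^2\le\tau^2 .
\]
It follows that
\begin{align*}
\frac12\frac d{d\sigma}\int w^2&=\int(\p_\sigma\Phi+\Phi_t^2)w^2-\int w_t^2+O(1)\\
&\le\frac\eta{2\sigma}\int\tau\ell w^2-\int(w_t^2+\tau^2w^2)+C .
\end{align*}
Choose $\eta=\min\{1/4,1/C_1\}$. By \eqref{hardy}, the right-hand side is at most $C\sigma^{-k}A$. At $\sigma=\sigma_0$ we have $h=16$, and hence $\Phi=0$. Thus, for all $\sigma$ under consideration,
\begin{equation}\label{L2}
\int e^{2\Phi}\chi^2u_\sigma^2\le C\theta^{-k}A .
\end{equation}

\smallskip
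\emph{Step 4. Pointwise estimates.} Suppose that $128\varkappa\le1$. Consider a point $(t,z)$ with $1\le d(z)\le3$ and
\[
b:=T-d(z)-|t|-128\varkappa>0 .
\]
Let $t_0$ be the point of $[-(T-4),T-4]$ nearest to $t$. At $(t,z)$ we have $\xi\ge1/2$ and
\[
\xi-|t-t_0|\ge\min\{1/2,\ b+127\varkappa\}.
\]
Therefore
\[
\zeta=\frac{\xi^2-(t-t_0)^2-16\varkappa}{\xi+\vartheta}\ge c\min\{b,1\}.
\]

Let $m=|u_\sigma(t,z)|\le1$, and assume first that $\zeta(t,z)\ge\sqrt\sigma$. On the space-time ball of radius $cm\sqrt\sigma$ about $(t,z)$ we have $\chi=1$, $|u_\sigma|\ge m/2$ and $\zeta\ge\zeta(t,z)/2$. By \eqref{L2},
\[
m^{n+3}\le C\theta^{-k}A\exp\big(-\zeta(t,z)^2/1024\sigma\big).
\]
This inequality is trivial when $\zeta(t,z)<\sqrt\sigma$. Fix $k_0\ge k$. For small $\theta$ we obtain
\begin{equation}\label{point}
|u_\sigma(t,z)|\le\tfrac12A\exp\big(-c_1\min\{b_+,1\}^2/\sigma\big),
\end{equation}
with a constant $c_1\le1/32$. The same estimate holds for $d(z)<1$, by the hypothesis and the inequality $|u_\sigma|\le|u_\sigma|^{1/2}$. It is trivial when $b\le0$.

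It remains to restore the constant in the exponent. Put $\sigma'=\sigma/c_1$. Apply \eqref{leak} to $u_\sigma$, with parameter $\sigma'-\sigma$ and half-width $b/2$, and use \eqref{point}. For $\rho'\le2$ this gives
\[
|u_{\sigma'}(t,z)|\le A\exp\big(-\min\{b_+,\rho'\}^2/16\sigma'\big),\qquad d(z)\le3 .
\]
Let $C_0=256^{1/\eta}/c_1$. If $\sigma'\ge C_0\sigma_0$, then $128\varkappa=\frac12(C_0\sigma_0/\sigma')^\eta$. This is at most $1$ and at most $\rho'(C_0\sigma_0/\sigma')^\eta$. Since $B(y',\rho')\subset B(y,3)$ and $d(z,y)\le d(z,y')+d(y,y')$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{UC}}
By \eqref{cost}, $\e\ge\theta^{1/16}$. If $d<3\e$, we take $y'=y$ and use \eqref{leak}. So assume that $d\ge3\e$ and $T\ge d$. Write $I=I_\e(\gamma)$ and
\[
\rho(a)=\frac{c_0}K\min\{\varrho(\gamma(a)),\,a,\,d-a\}.
\]
This function is $1/8$-Lipschitz. Put $a_0=\e$, $\rho_j=\rho(a_j)$ and $a_{j+1}=a_j+\rho_j$, and stop at the first index $J$ with $a_J\ge d-\e$. Then $\rho_{j+1}/\rho_j\in[1/2,2]$.

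Each of the intervals $[a_j,a_{j+1}]$ contributes at least $1/2$ to $\int da/\rho(a)$. Hence
\[
J\le CK\big(I+\log(1/\e)\big).
\]
Since $\varrho$ is $1$-Lipschitz, $I\ge\log\big(1+\e/(2\varrho(\gamma(a)))\big)$ for $a\in[\e,d-\e]$. Thus $\varrho(\gamma(a))\ge\e e^{-I}/2$ on this interval. If $N$ is large and $\theta$ is small, \eqref{cost} now gives
\[
C_0^J\theta\le\sqrt\theta,\qquad\rho_j\ge\theta^{1/16}\quad(0\le j\le J).
\]

Let $y_j=\gamma(a_j)$ and $T_j=T-(a_j-\e)$. Note that $T_j\ge d-a_j\ge8\rho_j$. We have $B(y_0,\rho_0)\subset B(z,3\e)$, so \eqref{leak} gives $\cP(y_0,\rho_0,T_0,\theta)$. By Lemma \ref{step}, $\cP(y_J,\rho_J,T_J,C_0^J\theta)$ holds.

We use this property at the point $y'=y_J$ with $\sigma=\sqrt\theta$. For $|t|\le T-d$ we have $b\ge\rho_J$, and so
\[
|u_{\sqrt\theta}(t,y')|\le\theta^{-k_0}\exp(-\theta^{-3/8}/16)\le\exp(-\theta^{-1/4}).\qed
\]

\section{Inverse problem with heat data. Theorems \ref{thm1} and \ref{thm2}}\label{s4}

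We may assume that $\delta$ is small, since otherwise it suffices to take $\cR=M_1\times M_2$ and $C$ large. Put
\[
L=\log(1/\delta),\qquad s_0=L^{-1/3},\qquad\theta=L^{-1/6}.
\]
Let $A_0$ be a constant to be fixed in Section \ref{s42}, and let $N_1=N(A_0+1)$. Define $\e,\mu,s$ by
\begin{equation}\label{param}
N_1K(\theta)\log(1/\e)=\log(1/\theta),\qquad\e=\mu^{2n+4},\qquad s=\mu^3 .
\end{equation}
Thus $\e=\exp(-c\sqrt{\log(1/\theta)})$ in the setting of Theorem \ref{thm1}, and $\e=L^{-c}$ in the setting of Theorem \ref{thm2}. It is therefore enough to prove both theorems with $C\e^c$ in place of $\omega(\delta)$.

We have $\e\ge\theta^{1/16}$ and $\log(1/\theta)\le(N_1\log(1/\e))^2$. Consequently $e^{-c/\mu}$ times any fixed power of $1/s_0$ is smaller than any fixed power of $\e$, once $\delta$ is small.

\subsection{From heat data to a contraction}
Write
\[
\Psi_i(t,a,z)=\cos(t\sqrt{-\Delta_i})H_i(a,\cdot,z)\in L^2(M_i).
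\]

\begin{lem}\label{model}
For $(z_1,z_2),(z_1',z_2')\in\cC$ we have
\begin{equation}\label{dist}
|d_1(z_1,z_1')-d_2(z_2,z_2')|\le\e/2 .
\end{equation}
Moreover, there is an operator $U:L^2(M_1)\to L^2(M_2)$ with $\|U\|\le1$ such that
\begin{equation}\label{U}
\|U\Psi_1(t,a,z_1)-\Psi_2(t,a,z_2)\|_2+\|U^*\Psi_2(t,a,z_2)-\Psi_1(t,a,z_1)\|_2\le e^{-3/\theta}
\end{equation}
for all $(z_1,z_2)\in\cC$, $|t|\le D+1$ and $s_0\le a\le2$.
\end{lem}

\begin{proof}
Let $F$ be holomorphic in $\{\operatorname{Re}w>0\}$, with values in a Hilbert space. Suppose that $\|F(w)\|\le C(1+(\operatorname{Re}w)^{-n/2})$, and that $\|F\|\le C\delta^c$ on $[1/2,1]$ or on $[1,2]$. Consider the half-plane $\{\operatorname{Re}w>s_0/4\}$ slit along that interval. By the Hopf lemma, the harmonic measure of the slit is at least $cs_0$ at points with $\operatorname{Re}w\ge s_0/2$ and $|w|\le3$. At these points the two-constants theorem gives
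\begin{equation}\label{two}
\|F(w)\|\le Cs_0^{-n/2}e^{-cs_0L}\le e^{-cL^{2/3}}.
\end{equation}

Apply this to $F(w)=H_1(w,z_1,z_1')-H_2(w,z_2,z_2')$. By Lemma \ref{varadhan}, both kernels are at least $e^{-CL^{1/3}}$ at $w=s_0$. So their logarithms differ there by at most $1$. Using Lemma \ref{varadhan} again, we see that the two distances differ by at most $Cs_0^{1/4}\le\e/2$. This is \eqref{dist}.

Let $\delta_1=\delta^{1/(4n+2)}$. Choose a maximal $\delta_1$-separated subset of $[1/2,1]\times\cC$. It has $m\le C\delta_1^{-2n-1}=C\delta^{-1/2}$ elements $(t^l,z_1^l,z_2^l)$. Let $W_i:\R^m\to L^2(M_i)$ send the $l$-th basis vector to $H_i(t^l,\cdot,z_i^l)$.

The entries of $G_i=W_i^*W_i$ are $H_i(t^l+t^{l'},z_i^l,z_i^{l'})$. By \eqref{data}, $\|G_1-G_2\|\le C\delta^{1/2}$, and hence $\|G_1^{1/2}-G_2^{1/2}\|\le C\delta^{1/4}$. Take the polar decompositions $W_i=V_iG_i^{1/2}$ and put $U=V_2V_1^*$. Then
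\[
UW_1-W_2=V_2(G_1^{1/2}-G_2^{1/2}),\qquad U^*W_2-W_1=V_1(G_2^{1/2}-G_1^{1/2}).
\]

By \eqref{ultra}, $H_i(t,\cdot,z)\in L^2(M_i)$ is uniformly Lipschitz in $(t,z)\in[1/2,1]\times M_i$. So for every $(z_1,z_2)\in\cC$ the function
\[
F(w)=UH_1(w,\cdot,z_1)-H_2(w,\cdot,z_2)
\]
has norm at most $C\delta_1$ on $[1/2,1]$, and therefore satisfies \eqref{two}. Now
\[
U\Psi_1(t,a,z_1)-\Psi_2(t,a,z_2)=\sum_{j\ge0}\frac{t^{2j}}{(2j)!}F^{(j)}(a).
\]
Cauchy's inequalities on the disc of radius $s_0/2$ about $a$ bound this sum by $\exp(2t^2/s_0-cL^{2/3})$, which is less than $e^{-3/\theta}/2$. The term with $U^*$ is treated in the same way.
\end{proof}

\subsection{Localization by vanishing conditions}\label{s42}
Choose a maximal family $(z_1^\alpha,z_2^\alpha)\in\cC$, $\alpha\in\mathcal A$, such that the points $z_1^\alpha$ lie in $B(p_1,R/2)$ and are $\e$-separated. By \eqref{net}, $|\mathcal A|\ge c\e^{-n}$. By \eqref{dist}, for each $i$ the balls $B(z_i^\alpha,\e/4)$ are disjoint, and $B(z_i^\alpha,4\e)\subset B(p_i,R)$.

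Call $\alpha$ \emph{good for} $y\in M_i$ if some point of $B(z_i^\alpha,\e/4)$ is joined to $y$ by a minimizing geodesic with $I_\e\le A_0\log(1/\e)$. By Lemma \ref{segment}, at most $C\e^{-n}/A_0$ indices fail to be good for a given point. We fix $A_0$ so large that, for every point of $M_1$ or $M_2$, at least $19/20$ of the indices are good.

\begin{lem}\label{test}
Let $\alpha$ be good for $y\in M_i$, let $T\ge d_i(y,z_i^\alpha)+2\mu$, and let $f\in L^2(M_i)$ with $\|f\|_2\le1$. Suppose that
\[
|\langle f,\Psi_i(t,s_0,z_i)\rangle|\le e^{-2/\theta}
\]
for $|t|\le T$ and all $(z_1,z_2)\in\cC$ with $d_i(z_i,z_i^\alpha)\le4\e$. Then
\[
|P_sf(y)|\le C\e s^{-n/4-1/2}.
\]
\end{lem}

\begin{proof}
By \eqref{ultra}, the wave $u=c\,s_0^{n/4+1/2}\cos(t\sqrt{-\Delta_i})P_{s_0}f$ satisfies \eqref{apriori}. Let $z\in B(z_i^\alpha,\e/4)$ be the initial point of a geodesic as in the definition of a good index. By \eqref{param}, this geodesic satisfies \eqref{cost}.

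The hypothesis and \eqref{net} give $|u|\le e^{-2/\theta}+\delta\le e^{-1/\theta}$ on $[-T,T]\times B(z,3\e)$. By Theorem \ref{UC}, there is a point $y'$ within distance $\e$ of $y$ such that $|u_{\sqrt\theta}(t,y')|\le\exp(-\theta^{-1/4})$ for $|t|\le\mu$.

Apply \eqref{leak} to $u_{\sqrt\theta}$ with the parameter $s-s_0-\sqrt\theta\in(0,s)$. We get
\[
|P_sf(y')|\le Cs_0^{-n/4-1/2}\big(\exp(-\theta^{-1/4})+e^{-1/4\mu}\big)\le\e .
\]
The gradient bound in \eqref{ultra} completes the proof.
\end{proof}

Let $\cK=P_sUP_s:L^2(M_1)\to L^2(M_2)$. It is a contraction with kernel
\[
k(x,y)=\langle UH_1(s,\cdot,x),H_2(s,\cdot,y)\rangle .
\]
Let $\cR$ be the set of all $(x,y)\in M_1\times M_2$ such that
\[
|d_1(x,z_1^\alpha)-d_2(y,z_2^\alpha)|\le4\mu\quad\text{for at least $9/10$ of the indices }\alpha .
\]
This set is compact, and it contains $\cC$ by \eqref{dist}.

\begin{lem}\label{kernel}
If $(x,y)\notin\cR$, then $|k(x,y)|\le\mu$. Moreover, for $0\le t\le1$,
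\begin{equation}\label{inter}
\|\cK1-1\|_\infty\le\mu,\qquad\|\cK^*1-1\|_\infty\le\mu,\qquad\|(\cK P_t-P_t\cK)f\|_\infty\le\mu\|f\|_2 .
\end{equation}
\end{lem}

\begin{proof}
Let $(x,y)\notin\cR$. Then some index $\alpha$ is good for both $x$ and $y$ and violates the inequality defining $\cR$. Since \eqref{U} is symmetric in $U$ and $U^*$, we may assume that
\[
d_2(y,z_2^\alpha)<d_1(x,z_1^\alpha)-4\mu .
\]
Put $T=d_1(x,z_1^\alpha)-2\mu$. Let $f$ be supported in $B(x,\mu)$ with $\|f\|_2\le1$, and let $(z_1,z_2)\in\cC$ with $d_2(z_2,z_2^\alpha)\le4\e$. Then $d_1(z_1,z_1^\alpha)\le5\e$.

By finite speed of propagation, $\cos(t\sqrt{-\Delta_1})f$ vanishes on $B(z_1,\mu/4)$ for $|t|\le T+\mu/2$. By \eqref{leak}, for $|t|\le T$ the $L^2$ norm of $\cos(t\sqrt{-\Delta_1})P_{s_0/2}f$ on this ball is at most $e^{-c\mu^2/s_0}$. We pair this function with $H_1(s_0/2,\cdot,z_1)$ and use \eqref{gauss} outside the ball. Since $s_0=\theta^2$, we obtain
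\[
|\langle f,\Psi_1(t,s_0,z_1)\rangle|\le Cs_0^{-n}e^{-c\mu^2/s_0}\le e^{-3/\theta},\qquad|t|\le T .
\]
By \eqref{U}, the function $Uf$ satisfies the hypothesis of Lemma \ref{test}. Hence $|P_sUf(y)|\le C\e s^{-n/4-1/2}$.

Now split $H_1(s,\cdot,x)$ into its parts inside and outside $B(x,\mu)$. Their $L^2$ norms are at most $Cs^{-n/4}$ and $Cs^{-n}e^{-1/4\mu}$, respectively. Thus
\[
|k(x,y)|\le C\e s^{-(n+1)/2}+Cs^{-2n}e^{-1/4\mu}\le\mu .
\]

To prove \eqref{inter}, note that $\langle1,\Psi_i\rangle=1$ and $P_t\Psi_i(t',s_0,z)=\Psi_i(t',s_0+t,z)$. Let $\|f\|_2\le1$. By \eqref{U}, each of the functions
\[
U1-1,\qquad U^*1-1,\qquad(UP_t-P_tU)f,
\]
after division by a constant, satisfies the hypothesis of Lemma \ref{test} with $T=D+1$, for every $\alpha$. Every point has a good index, so \eqref{inter} follows.
\end{proof}

\subsection{From the contraction to an almost isometry}
By \eqref{inter}, $\int k(x,y)\,dV_1(x)\ge1/2$ for every $y$. So $|k(x,y)|>\mu$ for some $x$, and then $(x,y)\in\cR$. The same holds with the roles of $x$ and $y$ exchanged. Thus $\cR$ is a correspondence. Since it is compact, there is a Borel map $\pi:M_2\to M_1$ with $(\pi(y),y)\in\cR$.

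Let $(x,y),(x',y')\in\cR$. For at least $4/5$ of the indices $\alpha$,
\[
|d_1(x,z)-d_1(x',z)|\le d_2(y,y')+9\mu\qquad\text{for all }z\in B(z_1^\alpha,\e/4).
\]
These balls have total volume at least $c$. By Lemma \ref{separation},
\begin{equation}\label{holder}
d_1(x,x')\le C\big(d_2(y,y')+\mu\big)^{1/\kappa}.
\end{equation}
In particular,
\begin{equation}\label{nu}
d_1(x,\pi(y))\le\nu:=C\mu^{1/\kappa}\qquad\text{for }(x,y)\in\cR .
\end{equation}

\begin{lem}\label{composition}
If $\|f\|_\infty+\Lip f\le1$ and $0\le t\le1$, then
\[
\|\cK f-f\circ\pi\|_2\le C\nu,\qquad\|P_t(f\circ\pi)-(P_tf)\circ\pi\|_2\le C\nu .
\]
\end{lem}

\begin{proof}
For $j\in\mathbb Z$ let $E_j=\{j\nu\le f<(j+1)\nu\}$ and $E_j^*=E_{j-1}\cup E_j\cup E_{j+1}$. If $y\in\pi^{-1}(E_j)$ and $x\notin E_j^*$, then $(x,y)\notin\cR$ by \eqref{nu}. Lemma \ref{kernel} therefore gives
\[
\cK f-f\circ\pi=\cK\big((f-j\nu)1_{E_j^*}\big)+O(\nu)\qquad\text{on }\pi^{-1}(E_j).
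\]
As $\cK$ is a contraction,
\[
\|\cK f-f\circ\pi\|_2^2\le C\nu^2\sum_j\Vol(E_j^*)+C\nu^2\le C\nu^2 .
\]
By \eqref{BE1}, this estimate also applies to $P_tf$. Combining the two estimates with the last inequality in \eqref{inter} gives the second claim.
\end{proof}

The last step is a quantitative form of the principle that a composition operator intertwining two heat semigroups comes from an isometry; compare \cite{ABE}.

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Fix $y'\in M_2$. Let $f=d_1(\cdot,\pi(y'))$, $F=f\circ\pi$ and $t=\nu^{4/(n+8)}$. Lemma \ref{composition}, applied to multiples of $f$ and $f^2$, gives
\[
P_t(F^2)-(P_tF)^2=\big(P_t(f^2)-(P_tf)^2\big)\circ\pi+O_{L^2}(\nu),
\]
where $O_{L^2}(\nu)$ denotes a function with $L^2$ norm at most $C\nu$.

We use the upper bound in \eqref{BE2} on $M_1$ and the lower bound on $M_2$. This yields
\[
|\nabla P_tF|^2\le e^{Ct}+O_{L^2}(\nu/t).
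\]
By \eqref{BE1} and \eqref{ultra},
\[
|\nabla P_{2t}F|^2\le e^{Ct}+C\nu t^{-1-n/4}\le1+Ct\qquad\text{everywhere on }M_2 .
\]
By \eqref{holder} and \eqref{moment}, $\|P_{2t}F-F\|_\infty\le C(\sqrt t+\mu)^{1/\kappa}\le C\e^c$. Hence, for all $y\in M_2$,
\[
d_1(\pi(y),\pi(y'))=F(y)-F(y')\le d_2(y,y')+C\e^c .
\]
In view of \eqref{nu}, we get $d_1(x,x')\le d_2(y,y')+C\e^c$ for all $(x,y),(x',y')\in\cR$. Exchanging the two manifolds, and $U$ with $U^*$, gives the opposite inequality. So $\cR$ has distortion at most $C\e^c$, and $d_{GH}(M_1,M_2)\le C\e^c$.

Finally, if $\|f\|_\infty+\Lip f\le1$, then Lemma \ref{composition} and \eqref{inter} give
\[
\int f\circ\pi\,dV_2=\langle f,\cK^*1\rangle+O(\nu)=\int f\,dV_1+O(\nu).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{gauss} and \eqref{ultra},
\[
j\le C(1+\lambda_j)^{n/2},\qquad\|\phi_j\|_\infty\le C(1+\lambda_j)^{n/4}.
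\]
Consider the series $H(t,z,z')=\sum_je^{-\lambda_jt}\phi_j(z)\phi_j(z')$ for $1\le t\le2$. On each manifold, the terms with $j>J$ contribute at most $Ce^{-cJ^{2/n}}$. The sums over $j\le J$ for the two manifolds differ by at most
\[
C\delta\sum_je^{-\lambda^1_j}(1+\lambda^1_j)^{n/2}\le C\delta .\qedhere
\]
\end{proof}

\section{Some remarks on extensions and open problems}\label{s5}

\begin{rem}
The bounds on $d_{GH}$ extend to Gromov--Hausdorff limits of manifolds in the respective classes. In particular, they hold for Einstein orbifolds that arise as non-collapsed limits. Indeed, heat kernels converge along such sequences \cite{Ding}. If two limit spaces have $\delta$-close heat data, we replace $\cC$ by a finite $\delta$-dense subset containing $(p_1,p_2)$ and lift it to the approximating manifolds. These manifolds eventually have $4\delta$-close heat data, and we pass to the limit. The observation ball may contain singular points.
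\end{rem}

\begin{rem}
We do not know whether the logarithmic rate of Theorem \ref{thm2} holds in the whole class $\mathfrak M$. The only loss in our proof is the factor $K$ in Lemma \ref{eikonal}. It appears because a bound on the Ricci tensor places the metric in $C^2_*$ and not in $C^{1,1}$. We have not tried to optimize the exponents $c$, and we prove no lower bounds for the modulus.
\end{rem}

\begin{rem}
The lower bound on the volume is essential for our use of \eqref{CN}. It would be interesting to know whether any modulus of continuity exists for collapsing Einstein manifolds of bounded diameter, with the heat kernel taken relative to the normalized volume.
\end{rem}

\end{document}
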